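# Finitely many singularities in planar Hele-Shaw flow, and the threshold for bubble breakup

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the singular times of a strictly increasing family of solutions of the planar obstacle problem are locally finite. For planar Hele-Shaw flow they were known to be countable. We show that every extinction, pinch-off and cusp, of any order, has an explicit self-similar profile, and we find the exact rates for contracting bubbles. Finally, we characterize the boundary between the bubbles that break up and those that do not, with no symmetry or genericity assumption. The main tool is an exact, order-preserving transformation from the obstacle problem to the Signorini problem.

## 1. Introduction

### 1.1 Setting

A *solution* in an open set $U\subset\mathbb C$ is a continuous $u\ge0$ with $\Delta u=\chi_{\{u>0\}}$. Put $K(u)=\{u=0\}$. A point of $\partial K(u)$ is *regular* if $K(u)$ is locally a closed domain with analytic boundary, and *singular* otherwise.

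Write $u\prec u'$ if $u<u'$ wherever $u>0$. An *increasing family* is a family of solutions $u_t$, with $t$ in an interval $J$, that is jointly continuous and satisfies $u_s\prec u_t$ for $s<t$. We write $K_t=K(u_t)$.

The main example is the contraction of air bubbles at unit suction rate. Let $B$ be a finite union of bounded $C^2$ Jordan domains with disjoint closures. Put
$$T=|B|,\qquad \Pi_B(z)=\frac1{2\pi}\int_B\log|z-\zeta|\,dA(\zeta).$$
The air domain at time $t\in(0,T]$ is $\operatorname{int}K_t$, where $u_t$, the time integral of the pressure, solves
$$\Delta u_t=\chi_{B\cap\{u_t>0\}}\ \text{ in }\mathbb C,\qquad \min u_t=0,\qquad u_t=\tfrac t{2\pi}\log|z|+O(1)\ \text{ at }\infty. \tag{1}$$
This is the usual weak solution. For $t<T$, the function $\Pi_B-u_t$ is the largest subharmonic minorant of $\Pi_B$ that grows at most like $\frac{T-t}{2\pi}\log|z|+O(1)$; see [HM]. At the final time, $u_T=\Pi_B-\min\Pi_B$.

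The singular points of a single solution were classified by Sakai [S1, S2]; see also [Ho]. We recover the classification in §3. After a rigid motion taking the point to $0$, either $K$ is locally an analytic arc, or one of the following holds near $0$. Here $n\ge1$, $\beta>0$, and $A_0$ is real analytic with $A_0(0)=A_0'(0)=0$.

- **Extinction point $E_n$.** The point is isolated in $K$. For $n\ge2$, $\min_yu(x,y)\sim\beta x^{2n}/2n$. For $n=1$, $u\sim\frac12(\lambda x^2+(1-\lambda)y^2)$ with $0<\lambda\le\frac12$, and $\beta=\lambda/(1-\lambda)$.
- **Neck $N_n$.** $K=\{|y-A_0(x)|\le h(x)\}$ with $h\sim\beta x^{2n}$.
- **Cusp $C_n$.** $K=\{x\le0,\ |y-A_0(x)|\le h(x)\}$ with $h\sim\beta|x|^{2n+1/2}$.

### 1.2 Previous results

Entov and Etingof [EE] gave sufficient conditions for the breakup of symmetric bubbles. They found the limiting shape at a final extinction point $E_n$ (Theorems 2.6–2.7) and derived the rate of partial extinction (Theorems 3.2–3.3). They stated without proof that there are finitely many changes of topology (Remark 2.1). They sketched an argument that a generic domain on the boundary between breaking and non-breaking domains develops a $5/2$-cusp (Theorem 9.1).

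Monneau [M] proved regularity for almost every parameter in the planar obstacle problem with increasing boundary data. Figalli, Ros-Oton and Serra [FRS] showed that the singular times of the planar injection flow have Hausdorff dimension at most $1/4$. Franceschini and Zatoń [FZ] showed that they are **at most countable**. This is the best result I know of.

Self-similar necks and cusps were obtained formally in [LBW] and [TWZ]. For a Hele-Shaw flow with a source, Collins, Kim and Munoz [CKM] recently proved limiting shapes and two-sided rates at singular points not of collision type. In the plane these are exactly the points $E_1$.

### 1.3 Results

Let $c_k=4^{-k}\binom{2k}k$ and $Q_k(X)=\sum_{j=0}^kc_jX^{k-j}$. Define an exponent $\mu$ and model sets $K_\mp$ in the $(X,Y)$-plane as follows.

| type | $\mu$ | $K_-$ (before) | $K_+$ (after) |
|---|---|---|---|
| $E_n$ | $2n-1$ | $Y^2\le(1-X^2)Q_{n-1}(X^2)^2$ | empty |
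| $N_n$ | $2n$ | $Y^2\le (X^{2n}+c_n)^2$ | $X^2\ge1,\ Y^2\le X^2(X^2-1)Q_{n-1}(X^2)^2$ |
| $C_n$ | $2n+\frac12$ | $Y^2\le(1-X)Q_{2n}(X)^2$ | $Y^2\le-(1+X)Q_{2n}(-X)^2$ |

**Theorem 1.** *Let $(u_t)$ be an increasing family and let $0$ be a singular point of $u_{t_0}$.*

*(a) There is a neighbourhood of $0$ in which $u_t$ has no singular point for any $t\ne t_0$ close to $t_0$. Consequently, the singular points $(z,t)$ in a compact subset of $U\times J$ occur at finitely many times.*

*(b) Suppose $0$ has type $E_n$, $N_n$ or $C_n$. There are lengths $\ell(t)\to0$ and real analytic functions $A_t$, converging to $A_0$, such that in the coordinates*
$$X=x/\ell,\qquad Y=(y-A_t(x))/(\beta\ell^\mu)$$
*the part of $K_t$ near $0$ converges to $K_-$ as $t\uparrow t_0$ and to $K_+$ as $t\downarrow t_0$. The boundaries converge smoothly on compact sets.*

Part (a) applies to the injection flow of [FRS, FZ], taken continuous up to the injection set. Indeed, every component of $\{u_s>0\}$ reaches that set, so $u_s\prec u_t$ by the strong maximum principle. That flow therefore has finitely many singular times in each compact interval of positive times.

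**Theorem 2.** *The flow (1) has finitely many singular points in $\mathbb C\times(0,T]$, each of type $E_n$, $N_n$ or $C_n$, and*
$$\#\{\text{extinction points}\}-\#\{\text{necks}\}=\#\{\text{components of }B\}.$$
*Let $(0,t_0)$ be singular and put $\tau=|t-t_0|$. For $t_0<T$, let $g\sim\frac1{2\pi}\log|z|$ be the Green function of $\mathbb C\setminus K_{t_0}$ with pole at infinity, extended harmonically over the isolated points of $K_{t_0}$. As $\tau\to0$:*

*(i) At a neck $N_n$, $\ \ell^{2n}\sim\kappa\tau/(\beta c_n)$, where $\kappa=\lim_{y\downarrow0}\frac{g(iy)+g(-iy)}{2y}\in(0,\infty)$.*

*(ii) At a cusp $C_n$, $\ \ell^{2n+1}\sim\kappa\tau/(2\beta c_{2n+1})$, where $\kappa=\lim_{x\downarrow0}g(x)/\sqrt x\in(0,\infty)$.*

*(iii) At a point $E_n$ with $t_0<T$, the vanishing bubble has area $S\sim4\pi n\,g(0)\,\tau/\log(1/\tau)$.*

*(iv) If the points of $K_T$ have types $E_{n_1},\dots,E_{n_k}$, the last bubbles have areas*
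$$S_i\sim\frac{n_i}{n_1+\dots+n_k}\,(T-t).$$

A Jordan domain $B$ *breaks up* if $\operatorname{int}K_t$ is disconnected for some $t$.

**Theorem 3.** *Consider bounded $C^k$ Jordan domains with the $C^k$ topology, $2\le k\le\infty$.*

*(a) $B$ breaks up if and only if its flow has a neck. This is an open condition.*

*(b) A domain that does not break up is a limit of domains that do if and only if its flow has a cusp or the global minimum of $\Pi_B$ is degenerate.*

The shape at a final extinction point and the formula in Theorem 2(iii) are those of [EE]. The new results are finiteness, convergence to the profile at every singularity of every order, the proofs of the rates (i) and (ii), the law (iv), and Theorem 3. Theorem 3 identifies the whole boundary of the set of breaking domains. I do not address the further assertion of [EE] that $5/2$-cusps are generic on it.

The coordinate $w$ used below is $(z+\mathcal S(z))/2$, where $\mathcal S$ is the Schwarz function; it appears in [LBW]. The Signorini problem serves as an approximation near singular points in [FRS, FZ, K], whereas here the reduction is exact. Squaring the complex gradient of a Signorini solution is a classical device of H. Lewy. Theorem 1(a) has a one-dimensional analogue in [KM].

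## 2. Standard facts

We use the following facts from [C1, C2, PSU]. Convergence of solutions is locally uniform.

**(O1)** Solutions are locally $C^{1,1}$, with bounds depending only on local bounds for $u$. If $u_j\to u$, then $u$ is a solution and the convergence is locally $C^1$. Each compact subset of $\operatorname{int}K(u)$ lies in $K(u_j)$ for large $j$.

**(O2)** At a singular point $K(u)$ has density zero. After a rigid motion, $u=p_\lambda+o(|z|^2)$, where $p_\lambda=\frac12(\lambda x^2+(1-\lambda)y^2)$ and $0\le\lambda\le\frac12$.

**(O3)** Let $u_j\to u$. In a fixed neighbourhood of a regular point of $u$, the sets $K(u_j)$ are, for large $j$, subgraphs with regular boundaries converging in $C^1$. In particular, limits of singular points are singular.

**(O4)** In $\{u>0\}$, pure second derivatives satisfy $u_{ee}\ge-\varpi(\operatorname{dist}(z,K(u)))$ locally. The modulus of continuity $\varpi$ depends only on local bounds for $u$.

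Write $w=\xi+i\eta$ and $D_r=\{|w|<r\}$. A *Signorini solution* is a continuous superharmonic function $v$ that is even in $\eta$, nonnegative on $\mathbb R$, and harmonic off $\{v=0\}\cap\mathbb R$. This class is closed under locally uniform limits.

**(L)** *Two Signorini solutions in $\mathbb C$ with bounded difference differ by a constant.*

Indeed, on $\{v>v'\}$ the function $v$ is harmonic and $v'$ is superharmonic. By symmetry $|v-v'|$ is subharmonic, and Liouville's theorem applies.

## 3. The transform

Let $u$ be a solution in $D_4$ with $|u-p_\lambda|\le\varepsilon_0$, where $\varepsilon_0$ is a small universal constant. Put $K=K(u)$, $R=[-1,1]^2$, $\mathbb D=D_{1/4}$ and $I=\mathbb D\cap\mathbb R$. By (O1) we may assume $|\nabla(u-p_\lambda)|\le\frac18$ on $R$. In particular, $K$ misses the horizontal sides of $R$.

**Lemma 4.** *If $\varepsilon_0$ is small enough, then $u_{yy}>0$ in $D_2\cap\{u>0\}$.*

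*Proof.* We use a maximum principle argument of Caffarelli. By (O1) and (O4) there is a small $d_0>0$ such that $u_{yy}-u/20\ge-1/80$ at points of $D_3\setminus K$ within distance $d_0$ of $K$.

Around any other point of $D_3\setminus K$, the function $u-p_\lambda$ is harmonic in a disc of radius $d_0$. At such a point $u_{yy}\ge\frac12-C\varepsilon_0d_0^{-2}\ge\frac14\ge u/20$.

For $z_1\in D_2\setminus K$, the function $u_{yy}-u/20+|z-z_1|^2/80$ is harmonic in $\{|z-z_1|<1\}\setminus K$. It is nonnegative on the circle, and by (O4) its lower limit on $\partial K$ is nonnegative. Hence $u_{yy}(z_1)\ge u(z_1)/20>0$. ∎

For $w\in\mathbb D$ define
$$L(z,w)=u(z)-\tfrac12(x-\xi)^2-y\eta+\tfrac12\eta^2,\qquad V(w)=\min_{|y|\le1}\max_{|x|\le1}L(z,w).$$
Put $v(w)=\frac12(V(w)+V(\bar w))$. Let $\Lambda$ be the set of $\xi\in I$ for which the slice $K\cap R\cap\{x=\xi\}$ is nonempty.

**Proposition 5.**

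*(a) $v$ is a Signorini solution in $\mathbb D$, and $\{v=0\}\cap I=\Lambda$.*

*(b) Let $F=v_\xi-iv_\eta$. Then $P=F^2$ extends holomorphically to $\mathbb D$, with $P\le0$ on $\Lambda$ and $P\ge0$ on $I\setminus\Lambda$. On $\Lambda$ we have $F(\xi+i0)=ih(\xi)$, where $h=\sqrt{-P}$.*

*(c) There is a holomorphic function $A$ in $\mathbb D$, real on $I$, such that*
$$K\cap R\cap\{x\in I\}=\{x\in\Lambda,\ |y-A(x)|\le h(x)\}. \tag{2}$$

*Proof.* Let $\Phi=x-u_x+iu_y$. On $K$ we have $\Phi=x$. In $\{u>0\}$ the map $\Phi$ is holomorphic, because $\Delta u=1$, and $\operatorname{Re}\Phi'=u_{yy}>0$ in $D_2$.

On each horizontal line in $R$, the Lipschitz function $x-u_x$ has derivative $u_{yy}>0$ off $K$ and derivative $1$ almost everywhere on $K$. On each vertical line, $u_y$ has positive derivative off $K$ and zero derivative almost everywhere on $K$. So $L$ is strictly concave in $x$ and convex in $y$. By the minimax theorem, its saddle points form a nonempty vertical segment, possibly a single point.

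The gradient bound gives $\pm L_x<0$ on $x=\pm1$ and $\pm L_y>0$ on $y=\pm1$. The saddle points are therefore interior, and they are exactly the solutions of $\Phi(z)=w$ in $R$.

If this fibre meets $\{u>0\}$, it is a single point, since $\Phi'\ne0$ there. Otherwise $w\in\Lambda$ and the fibre is the slice of $K$ over $w$. Thus $\Phi$ has a holomorphic inverse $Z:\mathbb D\setminus\Lambda\to R\cap\{u>0\}$. Differentiating $V(w)=L(Z(w),w)$ gives
$$V_\xi-iV_\eta=Z(w)-w=:H(w).$$
So the continuous function $V$ is harmonic off $\Lambda$. It vanishes on $\Lambda$. On $I\setminus\Lambda$ we have $V(\xi)\ge\min_yu(\xi,y)>0$.

Write $H=F+iA$, where
$$F=\tfrac12\big(H(w)+\overline{H(\bar w)}\big),\qquad A=\tfrac1{2i}\big(H(w)-\overline{H(\bar w)}\big).$$
These functions are bounded and are real on $I\setminus\Lambda$, and $F=v_\xi-iv_\eta$. As $w\to\xi\in\Lambda$, the point $Z(w)$ accumulates on the slice over $\xi$, so $\operatorname{Re}H\to0$. Hence $\operatorname{Im}A$ and $\operatorname{Im}F^2$ tend to zero at every point of $I$. By reflection, $A$ and $P=F^2$ extend holomorphically to $\mathbb D$.

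Being a square root of $P$, the function $F$ extends continuously to $I$ from above. On $\Lambda$ its boundary value is $ih$ with $h$ real, and
$$Z(\xi\pm i0)=\xi+i(A(\xi)\pm h(\xi)).$$
Points just above the slice over $\xi$ have $u_y>0$, so their images under $\Phi$ approach $\xi$ from above. Likewise, images of points just below the slice approach $\xi$ from below. The top and bottom of the slice are therefore at heights $A+h$ and $A-h$. This gives $h\ge0$ and (2). Finally,
$$\Delta v=-2h\,d\xi|_\Lambda\le0. \tag{3}$$
∎

**The transform preserves order.** Let $(x,y)$ and $(x',y')$ be saddle points at $w$ for two such solutions $u$ and $u'$. The saddle inequalities give
$$(u'-u)(x,y')\le V'(w)-V(w)\le(u'-u)(x',y). \tag{4}$$
In particular $u\le u'$ implies $V\le V'$, and $\|V'-V\|_\infty\le\|u'-u\|_\infty$.

If $u\prec u'$, then $v$ and $v'$ cannot agree on a disc around $0$. Otherwise $V=V'$ there, hence $Z=Z'$, hence $u=u'$ at the points $Z(w)$, where $u>0$.

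If $u_j\to u$, then $V_j\to V$ uniformly, so $Z_j\to Z$ locally uniformly off $\Lambda$. By Vitali's theorem, $P_j\to P$ and $A_j\to A$ locally uniformly in $\mathbb D$.

**Singular points.** Let $\xi\in\Lambda$. If $P(\xi)\ne0$, or if $\xi$ is a simple zero, then $\Lambda=\{P\le0\}$ near $\xi$. Near the slice, $K$ is then the smooth domain $\{(y-A(x))^2+P(x)\le0\}$. Otherwise (2) shows that $K$ has density zero at the point over $\xi$. Thus:

> The singular points over $I$ correspond exactly to the points of $\Lambda$ where $P=P'=0$.

Take such a point to be $0$. If $P\equiv0$, then $v\equiv0$ and $K$ is locally an analytic arc. Otherwise let $m=2\mu\ge2$ be the order of the zero. In the upper half-plane $F=\alpha w^\mu(1+O(w))$, with $\alpha^2$ real and nonzero. There are three cases.

- *$m$ is even and $\alpha$ is real.* Then $0$ is isolated in $\Lambda$. Since $v\ge0$ on $I$, we get $\mu=2n-1$ and $\alpha=\beta>0$.
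- *$m$ is even and $\alpha$ is imaginary.* Then $0$ is interior to $\Lambda$. Since $h\ge0$, we get $\mu=2n$ and $\alpha=i\beta$ with $\beta>0$.
- *$m$ is odd.* After rotating by $\pi$ if necessary, $\Lambda$ is locally $\{\xi\le0\}$. Since $v\ge0$ on $I$, we get $\alpha=\beta>0$. Since $h\ge0$, we get $\mu=2n+\frac12$.

In the coordinates of (O2) these are the types $E_n$, $N_n$ and $C_n$. Indeed, $Z(w)=w/(1-\lambda)+o(w)$ there. This gives $A'(0)=0$, shows that $\lambda>0$ exactly when $m=2$, and gives the value of $\beta$ in that case. For $E_n$ with $n\ge2$, the function $f(x)=\min_yu$ satisfies $f(\xi)\le v(\xi)\le f(\xi+F(\xi))$, so $f\sim\beta x^{2n}/2n$.

The construction commutes with the scaling $u\mapsto r^{-2}u(r\,\cdot)$. By (O2) it applies in a small square around any singular point of a solution $u_0$, and simultaneously to all solutions close to $u_0$. From now on we use it in the original units, keeping the names $R,\mathbb D,I$.

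## 4. Ordered perturbations: proof of Theorem 1

Let $0$ be a singular point of $u_0$. Objects attached to $u_0$ carry the subscript $0$. Let $u_j\to u_0$, with either $u_0\prec u_j$ for all $j$ (sign $s=+$) or $u_j\prec u_0$ for all $j$ (sign $s=-$). Then
$$s(v_j-v_0)\ge0,\qquad v_j\not\equiv v_0\text{ near }0. \tag{5}$$
It suffices to prove the local assertions of Theorem 1 along such sequences.

**Arcs.** Suppose $v_0\equiv0$. If $s=+$, then $v_j>0$ by the minimum principle, so $\Lambda_j=\emptyset$. If $s=-$, then $v_j=0$ on $I$ and $v_j<0$ off $I$, so $h_j>0$ by Hopf's lemma. In neither case is there a singular point over $I$.

Now assume $P_0\not\equiv0$. Fix $r$ with $\overline{D_{2r}}\subset\mathbb D$ and $P_0\ne0$ on $0<|w|\le2r$.

### Step 1. Expansions

For any solution $u$ close to $u_0$, the function $P$ has exactly $m$ zeros in $\overline{D_{2r}}$. Let $\rho$ be their largest modulus. It tends to $0$ as $u\to u_0$.

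For $\rho<|\xi|\le2r$, the functions $P$ and $P_0$ have the same sign. Where they are negative, $v=0$. Where they are positive, $v_\eta=0$. Separation of variables in $\{\rho<|w|<2r,\ \eta>0\}$ gives
$$v=\begin{cases}b\log|w|+\sum_{k\in\mathbb Z}a_k\operatorname{Re}w^k&(E_n),\\[2pt] \sum_{k\ne0}a_k\operatorname{Im}w^k&(N_n),\\[2pt] \sum_{k\in\mathbb Z}a_k\operatorname{Re}w^{k+1/2}&(C_n).\end{cases} \tag{6}$$
The coefficients are determined by Fourier integrals over two semicircles. Define:

| type | $\psi$ | $\nu$ | $\gamma$ |
|---|---|---|---|
| $E_n$ | $\log\lvert w\rvert$ | $2n$ | $c_n$ |
| $N_n$ | $\operatorname{Im}w$ | $2n$ | $c_n$ |
| $C_n$ | $\operatorname{Re}\sqrt w$ | $2n+1$ | $2c_{2n+1}$ |

In each case let $b=b(u)$ be the coefficient of $\psi$ in (6). Note that $b(u_0)=0$. Define $\ell=\ell(u)\ge0$ by
$$|b|=\beta\gamma\ell^\nu. \tag{7}$$
The key property of (6) is that *every mode that grows at infinity, other than $\psi$, grows faster than $\psi$ and changes sign on the upper semicircle.*

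### Step 2. Models

Let $v_h=\operatorname{Re}(\alpha w^{\mu+1})/(\beta(\mu+1))$ in the upper half-plane, extended evenly. It is the limit of $v_0(\rho w)/(\beta\rho^{\mu+1})$ as $\rho\to0$. Define $F_*$ in the upper half-plane as follows, with square roots positive for large real $w$:
$$\begin{aligned}
E_n,\ s=-:&\quad Q_{n-1}(w^2)\sqrt{w^2-1};\\
N_n,\ s=-:&\quad i(w^{2n}+c_n);& s=+:&\quad iwQ_{n-1}(w^2)\sqrt{w^2-1};\\
C_n,\ s=-:&\quad Q_{2n}(w)\sqrt{w-1};& s=+:&\quad Q_{2n}(-w)\sqrt{w+1}.
\end{aligned}$$
Recall that $\sum c_kq^k=(1-q)^{-1/2}$. Clearly $Q_k>0$ on $[0,\infty)$. Also $Q_{2n}>0$ on all of $\mathbb R$, because Taylor's formula gives $\sum_{k\le2n}c_kq^k>(1-q)^{-1/2}$ for $q<0$.

Let $\Lambda_*$ be the projection of the model set $K_\pm$ with sign $s$ to the $X$-axis. Let $v_*=\operatorname{Re}\int F_*\,dw$, with base point in $\Lambda_*$, extended evenly. The positivity of these polynomials shows that:

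- $F_*\in i[0,\infty)$ on $\Lambda_*$;
- $v_*=0$ on $\Lambda_*$ and $v_*>0$ on $\mathbb R\setminus\Lambda_*$ (for $N_n$ with $s=+$, use that $F_*$ is odd on $(-1,1)$);
- the only zeros of $F_*^2$ in $\Lambda_*$ are its endpoints, and they are simple.

In particular $v_*$ is a Signorini solution. From
$$Q_k(X)\sqrt{X-1}=X^{k+1/2}-c_{k+1}X^{-1/2}+O(X^{-3/2})$$
we get, in all five cases,
$$v_*=v_h+s\gamma\psi+O(1)\quad\text{at infinity}. \tag{8}$$

The remaining case, $E_n$ with $s=+$, is immediate. There $\Lambda_j\cap D_{2r}\subset\{0\}$, so $v_j-v_0$ is harmonic in the punctured disc, and hence in $D_{2r}$. By (5) it is positive, so $\Lambda_j\cap D_{2r}=\emptyset$. We exclude this case from now on.

### Step 3. Blow-up

The set $\Lambda_j$ meets $[-\rho_j,\rho_j]$. If $s=-$, it contains $0$. If $s=+$, then $P_j<0$ on $[-2r,-\rho_j)$, so it contains $-\rho_j$.

If $\rho_j=0$, then $v_j-v_0$ vanishes at $0$ together with its gradient. This contradicts (5) and Hopf's lemma in the upper half-disc. So $\rho_j>0$.

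Put $\tilde v_j(w)=v_j(\rho_jw)/(\beta\rho_j^{\mu+1})$ and $\tilde P_j(w)=P_j(\rho_jw)/(\beta^2\rho_j^m)$. Factor $P_j=e_j\prod_{k=1}^m(w-w_{j,k})$. By the maximum principle, $e_j\to P_0/w^m$ uniformly on $D_{2r}$. Along a subsequence, therefore,
$$\tilde P_j\to P_\infty=\pm\prod_{k=1}^m(w-w_k),\qquad\max_k|w_k|=1.$$
We have $|\nabla\tilde v_j|^2=|\tilde P_j|$, and $\tilde v_j$ has a zero in $[-1,1]$. So a further subsequence converges locally uniformly to a Signorini solution $v_\infty$ in $\mathbb C$. It has polynomial growth, and the square of its complex gradient is $P_\infty$.

For $|w|>1$, the difference $v_\infty-v_h$ has an expansion (6) with finitely many growing modes. By (5), $s(v_\infty-v_h)\ge0$. The fastest growing mode cannot change sign, so
$$v_\infty=v_h+b_\infty\psi+O(1),\qquad sb_\infty\ge0.$$
If $b_\infty=0$, then (L) gives $P_\infty=\pm w^m$, which is false. Hence $b_\infty=s\gamma\theta^\nu$ with $\theta>0$. By (8) and (L),
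$$v_\infty(w)=\theta^{\mu+1}v_*(w/\theta).$$
There is no additive constant, because both sides have minimum $0$ on $\mathbb R$.

Reading off coefficients on the semicircles of radii $2\rho_j$ and $3\rho_j$ gives $b(u_j)/(\beta\rho_j^\nu)\to b_\infty$. That is, $\ell_j/\rho_j\to\theta$. This argument applies to every subsequence. Hence $\ell_j\asymp\rho_j$, and along the full sequence
$$\frac{v_j(\ell_jw)}{\beta\ell_j^{\mu+1}}\to v_*,\qquad\frac{P_j(\ell_jw)}{\beta^2\ell_j^m}\to F_*^2\qquad\text{locally uniformly in }\mathbb C. \tag{9}$$

### Step 4. Conclusion

Let $\xi_j\in\Lambda_j\cap[-2r,2r]$ be a zero of $P_j$. Then $\xi_j/\ell_j$ is bounded. By (9), each of its limit points is a zero of $F_*^2$ at which $v_*=0$. Such a point is an endpoint of $\Lambda_*$ and a simple zero. By Hurwitz's theorem, $\xi_j$ is a simple zero for large $j$. So $u_j$ has no singular point in $R$ over $[-2r,2r]$.

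This proves the first assertion of (a). The second follows by compactness, since the singular set is closed by (O3).

Conversely, near each endpoint of $\ell_j\Lambda_*$ there is exactly one zero of $P_j$. It is real and simple, so it is an endpoint of $\Lambda_j$. Every endpoint of $\Lambda_j$ is a zero of $P_j$. Hence $\Lambda_j\cap[-2r,2r]$ has the same interval structure as $\Lambda_*$, and its rescaled endpoints converge to those of $\Lambda_*$.

Part (b) now follows from (2) and (9), because $Y^2+F_*(X)^2$ has nonzero gradient on the boundary of the model set. ∎

## 5. Contracting bubbles: proof of Theorem 2

### 5.1 Basic properties

Suppose $\bar u\ge0$ is continuous, $\Delta\bar u\le\chi_B$, and $\bar u\ge\frac t{2\pi}\log|z|-O(1)$. Then $(u_t-\bar u)^+$ is bounded, subharmonic and zero on $K_t$. Hence $u_t\le\bar u$. This comparison gives uniqueness in (1) and monotonicity in $t$.

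By Liouville's theorem,
$$u_t=\Pi_{B\setminus K_t}+\text{const},\qquad|B\cap K_t|=T-t. \tag{10}$$
These potentials are locally bounded in $W^{2,p}$ for all $p<\infty$. Limits of solutions of (1) again solve (1), because the Laplacian of a $W^{2,p}$ function vanishes almost everywhere on its zero set. By uniqueness, $u_t$ depends continuously on $(B,t)$.

Outside $\bar B$ the function $u_t$ is harmonic and positive. Since $u_t\in C^1$, Hopf's lemma excludes zeros on $\partial B$. So $K_t$ is a compact subset of $B$.

By the maximum principle $\{u_s>0\}$ has no bounded component, so it is connected. For $s<t$, the function $u_t-u_s$ is nonnegative, harmonic and unbounded there, hence positive. Thus $(u_t)$ is an increasing family in $B$.

Arcs do not occur. The other singular points are isolated in the singular set, so the arc points of $K_t$ form a compact one-manifold without boundary. If it were nonempty, it would contain a Jordan curve separating $\{u_t>0\}$.

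### 5.2 Short times

**Lemma 6.** *Let $B_j\to B$ in $C^2$ and $t_j\downarrow0$, and let $u_j$ be the corresponding solutions of (1). For large $j$, the set $K(u_j)$ has no singular points and has exactly one component in each component of $B_j$.*

*Proof.* Let $d_j$ be the signed distance to $\partial B_j$, negative inside. For small $\delta\ge0$, the sets $\{d_j\le-\delta\}$ satisfy uniform interior and exterior disc conditions. Their exterior Green functions $g_j^\delta\sim\frac1{2\pi}\log|z|$, extended by zero, therefore satisfy
$$|\nabla g_j^\delta|\le C,\qquad g_j^\delta\ge c\min\big((d_j+\delta)^+,1\big).$$
Put $M=C^2/c$ and $\delta=Mt_j$. Define $\phi$ by $\phi(0)=0$ and $\phi'(q)=\min(q/C^2,t_j)$. Then
$$\Delta\phi(g_j^\delta)\le\chi_{\{0<g_j^\delta<C^2t_j\}}\le\chi_{B_j},$$
so $u_j\le\phi(g_j^\delta)\le t_jg_j^\delta$ by comparison. Also $u_j\ge t_jg_j^0$ by the maximum principle. Hence
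$$ct_j\min(d_j^+,1)\le u_j\le Ct_j(d_j+Mt_j)^+. \tag{11}$$

Take any $z_j\in\partial K(u_j)$. Put the origin at the nearest point of $\partial B_j$, with the $y$-axis along the outer normal. A subsequence of $t_j^{-2}u_j(t_j\,\cdot)$ converges locally in $C^1$ to a function $u_\infty$ with
$$\Delta u_\infty=\chi_{\{y<0\}\cap\{u_\infty>0\}},\qquad cy^+\le u_\infty\le C(y+M)^+.$$
Interior estimates show that $\nabla u_\infty$ is bounded. The function $\partial_xu_\infty$ is harmonic where $u_\infty>0$ and vanishes elsewhere. Its modulus is thus bounded and subharmonic, hence zero. It follows that $u_\infty=\frac12((y+a)^+)^2$ for $y\le0$, with $c\le a\le M$.

By (O1) and (O3), for large $j$ the point $z_j$ is regular, and a vertical segment in $K(u_j)$ joins it to $\{d_j\le-Mt_j\}$. This last set lies in $K(u_j)$ by (11), and it has exactly one component in each component of $B_j$. Since the points $z_j$ were arbitrary, the lemma follows. ∎

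By Lemma 6, the singular set of the flow is a compact subset of $B\times(0,T]$. By Theorem 1 and the absence of arcs, it is discrete. So it is finite.

### 5.3 Counting

At a nonsingular time, $K_t$ is a compact surface with boundary, and its complement is connected. Its number of components $\mathcal N(t)$ therefore equals its Euler characteristic. By (O3), $\mathcal N$ is constant between singular times.

At a singular time, surround the singular points by disjoint boxes $R\cap\{|x|\le r\}$. Outside the boxes, $\partial K_t$ varies continuously in $C^1$, and it crosses their sides transversally. So the topology outside the boxes does not change, and neither do the segments along which the inner parts are attached.

By Step 4 and (2), the part of $K_t$ in a box is one topological disc just before the singular time. Just afterwards it is empty for $E_n$, two discs for $N_n$, and one disc for $C_n$. By additivity of the Euler characteristic,
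$$\text{the jump of }\mathcal N=\#\{\text{necks}\}-\#\{\text{extinction points}\}\quad\text{at that time}. \tag{12}$$
The set $K_T$ has zero area, so it consists of extinction points, and all remaining components vanish there. Together with Lemma 6, this proves the counting formula.

### 5.4 Linearization

For §6 we also let $B$ vary. Given a smooth compactly supported vector field $W$, put $B^\varepsilon=(\mathrm{id}+\varepsilon W)(B)$. Fix $t_0<T$ and put $K=K_{t_0}$. Let $G(z,\zeta)\sim-\frac1{2\pi}\log|z-\zeta|$ be the Green function of $\hat{\mathbb C}\setminus K$, so that $g=G(\cdot,\infty)$. Let $\mathbf n$ be the outer normal of $B$.

**Lemma 7.** *Let $u_j$ solve (1) for $B^{\varepsilon_j}$ at time $t_j$. Suppose that $0<\delta_j=|\varepsilon_j|+|t_j-t_0|\to0$, that $\varepsilon_j/\delta_j\to\dot\varepsilon$, and that $(t_j-t_0)/\delta_j\to\dot t$. Then $\omega_j=(u_j-u_{t_0})/\delta_j$ is locally uniformly bounded in $\mathbb C$. It converges locally uniformly in $B\setminus K$ to*
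$$\omega=\dot t\,g-\dot\varepsilon\int_{\partial B}G(\cdot,\zeta)\,W\!\cdot\mathbf n\,|d\zeta|.$$
*At a singular point of $u_{t_0}$, the quotients $(v_j-v_0)/\delta_j$ are uniformly bounded and converge off $\mathbb R$ to*
$$\mathcal T\omega(w):=\tfrac12\big(\omega(Z_0(w))+\omega(Z_0(\bar w))\big).$$

*Proof.* Let $\Sigma_j=B^{\varepsilon_j}\triangle B$. It lies within distance $O(|\varepsilon_j|)$ of $\partial B$. Kato's inequality gives $\Delta|\omega_j|\ge-\chi_{\Sigma_j}/\delta_j$.

Fix a closed disc in $\operatorname{int}K$, and let $G'$ be the Green function of its exterior. By (O1), $\omega_j$ vanishes on this disc for large $j$. The maximum principle gives
$$|\omega_j|\le G'(\cdot,\infty)+\delta_j^{-1}\int_{\Sigma_j}G'(\cdot,\zeta)\,dA(\zeta)\le G'(\cdot,\infty)+C.$$
Any subsequential limit $\omega'$ in $\mathbb C\setminus K$ satisfies $\Delta\omega'=\dot\varepsilon\,W\!\cdot\mathbf n\,|d\zeta|$, a measure on $\partial B$. By the maximum principle outside a large disc, $\omega'=\frac{\dot t}{2\pi}\log|z|+O(1)$ at infinity.

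At a regular point of $\partial K$, take a small internally tangent disc $\{|z-z_1|<\varrho\}$. For large $j$, the function $|\omega_j|$ is subharmonic in the doubled disc, and by (O1) it vanishes on any given smaller concentric disc. Hence $|\omega'|\le C\log(|z-z_1|/\varrho)$ nearby, and $\omega'$ tends to $0$ at the regular point.

So $\omega'-\omega$ is bounded and harmonic in $\mathbb C\setminus K$, and vanishes at all but finitely many boundary points. It is therefore zero. The last assertion follows from (4) and $Z_j\to Z_0$. ∎

### 5.5 Rates

*Necks and cusps.* The function $\mathcal Tg$ is bounded, positive and harmonic in the upper half-disc. On both real radii it satisfies the boundary conditions of Step 1. So its expansion (6) contains only positive powers.

By positivity, its lowest term is $\kappa\psi$ with $\kappa>0$. Since $Z_0(w)=w+o(w)$, Harnack's inequality identifies $\kappa$ with the limit stated in the theorem. Lemma 7 with $W=0$ gives $b(u_t)\sim\kappa(t-t_0)$. Now (7) gives (i) and (ii).

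*Extinction points.* Let $t<t_0$. By (2) and (3), the vanishing bubble has area $S=-2\pi b$. By Step 3, $S\asymp\rho^{2n}$.

The mean of $v_t$ over $|w|=\varrho$ is $a_0+b\log\varrho$ for $\rho<\varrho<2r$. At $\varrho=2\rho$ this mean is $O(S)$, again by Step 3. The function $v_0$ is harmonic in $D_{2r}$ and has mean zero. Hence the mean $\mathfrak m(t)$ of $v_0-v_t$ over $|w|=r$ satisfies
$$\mathfrak m(t)=\frac{S\log(1/S)}{4\pi n}+O(S). \tag{13}$$
If $t_0<T$, then $\mathcal Tg$ is harmonic in $D_{2r}$, and Lemma 7 gives $\mathfrak m(t)\sim g(0)\tau$. This proves (iii).

If $t_0=T$, then (10) gives $u_T-u_t=\Pi_{K_t}+C(t)$, with $C(t)$ constant in space. On compact sets disjoint from $K_T$ we have $\Pi_{K_t}=O(\tau)$. By (4), $\mathfrak m(t)=C(t)+O(\tau)$ at each point of $K_T$. So (13) gives
$$\frac{S_i\log(1/S_i)}{4\pi n_i}=C(t)+O(\tau),\qquad\sum_iS_i=\tau.$$
Applying this to the largest $S_i$ shows that $C(t)/\tau\to\infty$. The left-hand sides are therefore asymptotically equal. Taking logarithms gives $\log S_i\sim\log S_j$, and then $S_i/n_i\sim S_j/n_j$. This proves (iv). ∎

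**Remark.** For the flow (1), at points $E_n$ and $C_n$, one may use the fixed curve $A_0$ in place of $A_t$ in Theorem 1(b). The odd part of $V$ is harmonic with complex gradient $iA$. So near $0$,
$$|A_t-A_0|\le C\sup_R|u_t-u_{t_0}|=O(\tau\log(1/\tau))$$
by (4) and (10). By the rates above, this is $o(\ell^\mu)$.

## 6. The threshold: proof of Theorem 3

### Part (a)

Suppose the flow has no neck. By (12), $\mathcal N=1$ at all nonsingular times before $T$. We have $K_t=\bigcap_{s<t}K_s$, and by (O1) also $\operatorname{int}K_t=\bigcup_{s>t}\operatorname{int}K_s$ for $t<T$. So all these sets are connected, and $K_T$ is a single point.

Suppose the flow has a neck, and let $t_0<T$ be the first time at which one occurs. As above, $K_{t_0}$ is connected. It has positive area, so it has no isolated point. By (12), $\mathcal N\ge2$ just after $t_0$.

At such a time, a Jordan curve in $\{u_t>0\}$ separates two closed discs in $\operatorname{int}K_t$. By (O1), this persists under small changes of $B$. This proves (a).

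### Part (b): necessity

Suppose $B$ does not break up, has no cusp, and has a nondegenerate minimum. Then its only singular point is a point $E_1$ at time $T$.

Suppose $B_j\to B$ and the flow of $B_j$ has a neck at $(z_j,t_j)$. By Lemma 6 and (O3), these necks converge to the point $E_1$. There $P_0$ has a zero of order two, so $P_j$ has only two zeros nearby. But by §3 a neck requires a zero of order at least four. This is a contradiction.

### Part (b): sufficiency

Assume that no domain in some neighbourhood of $B$ breaks up. By the proof of (a), all their sets $K_t$ are connected, and each of their potentials has a unique minimum point. We show that a degenerate minimum and a cusp are both impossible for $B$.

**A degenerate minimum.** Suppose the minimum is at $0$ and $\partial_x^2\Pi_B(0)=0$. The first variation of $\Pi_B$ along $W$ is
$$\frac1{2\pi}\int_{\partial B}\log|z-\zeta|\,W\!\cdot\mathbf n\,|d\zeta|.$$
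The real and imaginary parts of $\zeta^{-1}$ and $\zeta^{-2}$ are linearly independent on $\partial B$, by the maximum principle outside $B$. So we can choose $W_1,W_2,W_3$ whose first variations are $x$, $y$ and $y^2-x^2$, up to constants and terms $O(|z|^3)$.

For small $a\in\mathbb R^3$, let $\Pi^a$ be the potential of $(\mathrm{id}+\sum a_iW_i)(B)$. It is smooth in $(a,z)$ near $(0,0)$. By the implicit function theorem, the equation $\nabla\Pi^a(z)=0$ is locally equivalent to $(a_1,a_2)=\Theta(z,a_3)$, where $\Theta(0,a_3)=O(a_3^2)$.

The minimum point $z(a)$ of $\Pi^a$ is unique, hence continuous in $a$. The map $(a_1,a_2)\mapsto z(a_1,a_2,0)$ has the left inverse $\Theta(\cdot,0)$. It is thus injective on a small closed disc, and has degree $\pm1$ at $0$.

So for each small $a_3>0$ there is $(a_1,a_2)$ in that disc with $z(a)=0$. Then $(a_1,a_2)=O(a_3^2)$, and
$$\partial_x^2\Pi^a(0)=-2a_3+O(a_3^2)<0.$$
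This is impossible at a minimum.

**A cusp.** Suppose $(0,t_0)$ is a cusp, and fix any $W$. For $(\varepsilon,t)$ near $(0,t_0)$, apply the transform to the flow of $B^\varepsilon$. We have $-2r\in\Lambda$ and $2r\notin\Lambda$.

If $\xi\in(-2r,2r)\setminus\Lambda$, the part of $K_t\cap R$ over $(\xi,2r)$ is a proper open and closed subset of $K_t$. Since $K_t$ is connected, this part is empty. Hence
$$\Lambda\cap[-2r,2r]=[-2r,x_*(\varepsilon,t)].$$
The endpoint $x_*$ is upper semicontinuous because $v$ varies continuously. It is lower semicontinuous because $P$ varies continuously and is negative at all but finitely many points of this interval.

By Step 4, $x_*(0,t)$ is positive just before $t_0$ and negative just after. So there are $\varepsilon_j\downarrow0$ and $t_j\to t_0$ with $x_*(\varepsilon_j,t_j)=0$.

For these parameters, the expansion $v_j=\sum a_k\operatorname{Re}w^{k+1/2}$ holds for all $0<|w|<2r$. Since $\nabla v_j$ is bounded, $a_k=0$ for $k\le0$. Since $v_j\ge0$ on the positive axis, $a_1\ge0$. For $v_0$, both $a_0$ and $a_1$ vanish, because $\mu+1\ge7/2$. Along a subsequence, Lemma 7 therefore gives
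$$a_0(\mathcal T\omega)=0,\qquad a_1(\mathcal T\omega)\ge0.$$

Put $\alpha_k(\zeta)=a_k(\mathcal TG(\cdot,\zeta))$. These relations become
$$\dot t\,\alpha_0(\infty)=\dot\varepsilon\int_{\partial B}\alpha_0\,W\!\cdot\mathbf n\,|d\zeta|,\qquad\dot t\,\alpha_1(\infty)\ge\dot\varepsilon\int_{\partial B}\alpha_1\,W\!\cdot\mathbf n\,|d\zeta|.$$
Since $\alpha_0(\infty)=\kappa>0$ and $\dot\varepsilon+|\dot t|=1$, we have $\dot\varepsilon>0$. With $c=\alpha_1(\infty)/\kappa$, it follows that
$$\int_{\partial B}(\alpha_1-c\alpha_0)\,W\!\cdot\mathbf n\,|d\zeta|\le0.$$
As $W$ was arbitrary,
$$\alpha_1=c\,\alpha_0\quad\text{on }\partial B. \tag{14}$$

We show that (14) is false. The set $K_{t_0}$ is connected, has connected complement, and has only regular points and cusps on its boundary. So it is a closed Jordan domain. Let $\Psi$ map its exterior in $\hat{\mathbb C}$ conformally onto the right half-plane, with $\Psi(0)=0$.

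By reflection, $\Psi(Z_0(w))=\varphi(\sqrt w)$, where $\varphi$ is holomorphic near $0$ and $\varphi(0)=0$. By Hopf's lemma, $\varphi'(0)>0$. With $q=1/\Psi(\zeta)$, for small $w$,
$$2\pi G(Z_0(w),\zeta)=\log\left|\frac{1+\bar q\,\varphi(\sqrt w)}{1-q\,\varphi(\sqrt w)}\right|=\operatorname{Re}\sum_{k\ge1}\frac{q^k-(-\bar q)^k}{k}\,\varphi(\sqrt w)^k.$$
Symmetrizing under $w\mapsto\bar w$ replaces each Taylor coefficient in $\sqrt w$ by its real part. Hence
$$\alpha_0=\frac{\varphi'(0)}\pi\operatorname{Re}q,\qquad\alpha_1=\frac{\varphi'(0)^3}{3\pi}\operatorname{Re}q^3+(\text{a harmonic polynomial in }q\text{ of degree}\le2).$$
So $\alpha_1-c\alpha_0$ is a nonzero harmonic polynomial in $q$. By the maximum principle, it cannot vanish on the Jordan curve $q(\partial B)$. This contradicts (14) and completes the proof. ∎
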